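\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sel}{Sel}
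\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Quaternionic surfaces and undecidability]{Quaternionic abelian surfaces and undecidability of rational points over all number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that $\ZZ$ is Diophantine in every number field, conditional on the Birch--Swinnerton-Dyer conjecture and on modularity for abelian surfaces with quaternionic multiplication. Under these conjectures, Hilbert's tenth problem is therefore undecidable over every number field, and no computable refinement of the Brauer--Manin obstruction explains all failures of the Hasse principle. For an extension $L/K$ of even degree, this holds over $L$ even among varieties whose failure over $K$ is explained by the Brauer--Manin obstruction. The main step bounds the Faltings height of a quaternionic surface with large Galois image by a power of its conductor, over a totally imaginary field.
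\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $X$ be a smooth, projective, geometrically connected variety over a number field $K$. The Brauer--Manin set lies between its rational and its adelic points:
$$X(K)\subset X(\AA_K)^{\Br}\subset X(\AA_K).$$
It detects the existence of a rational point on Ch\^atelet surfaces \cite{CTSSD}, and conjecturally on curves \cite{St}. In general it does not, as Skorobogatov \cite{Sk} showed, and neither does its \'etale refinement, as Poonen \cite{Po10} showed. Wu \cite{Wu}, following Liang \cite{Li}, found that the obstruction can be sufficient for $X$ over $K$ and insufficient over a finite extension $L$. The general constructions in \cite{Wu} assume Stoll's conjecture. For the Hasse principle, they leave out the extensions of even degree in which $L$ has no real place.

In these examples, the absence of rational points still has a finite proof, so one may hope for a better obstruction. By a \textsf{computable obstruction} over $K$ we mean a recursively enumerable class of $K$-varieties, none of which has a rational point. This covers every obstruction whose presence can be certified by a finite computation. Since one can search for points and certificates in parallel, a computable obstruction explaining all failures of the Hasse principle would decide whether $X(K)$ is empty. By \cite[Theorem 1.1]{Po09}, it would solve Hilbert's tenth problem over $K$.

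For rings of integers, Mazur and Rubin \cite{MR10} deduced undecidability from the finiteness of Tate--Shafarevich groups. The hypothesis was removed in \cite{KP} and \cite{ABHS}. For $\QQ$, undecidability was announced by OpenAI \cite{OAI}, along lines going back to Pheidas \cite{Ph}. Bhargava and Burungale then proved that $\ZZ$ is Diophantine in $\QQ$ \cite{BB1} and in every totally real field \cite{BB2}. For fields with a complex place, they obtain this conclusion from the $abc$ conjecture \cite[Corollary 1.4]{BB2}; see also Pasten and Vidaux \cite{PV}. Total reality is needed for one height inequality, which they prove by finding abelian surfaces in Jacobians of Shimura curves. Over a field with a complex place, modularity supplies no such Jacobian.

\subsection{Questions}

\begin{question}\label{Q1}
Is there a number field over which some computable obstruction explains all failures of the Hasse principle?
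\end{question}

\begin{question}\label{Q2}
Let $L/K$ be a nontrivial extension of number fields. Consider only those $X$ whose failure of the Hasse principle over $K$ is explained by the Brauer--Manin obstruction. Is there a computable obstruction over $L$ that explains all failures of the Hasse principle among the varieties $X_L$?
\end{question}

\subsection{Main result for quaternionic abelian surfaces}
We use two standard conjectures on abelian surfaces with quaternionic multiplication (QM surfaces): the Birch--Swinnerton-Dyer conjecture (Conjecture \ref{BSD}) and modularity (Conjecture \ref{Mod}). The three theorems below are conditional on both, and we have not been able to remove either. No Diophantine inequality of $abc$, Szpiro or Vojta type is assumed.

The integer $e$ in the following statement measures the Galois image; see Definition \ref{regular}.

\begin{theorem}[Theorem \ref{height}]
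Let $K$ be a totally imaginary number field, and assume Conjectures \ref{BSD} and \ref{Mod}. There is a constant $\kappa=\kappa(K)$ such that the stable Faltings height of every $e$-regular QM surface $A$ over $K$ satisfies
$$h_F(A)\le \bigl(e\cdot\Nm(\operatorname{cond}A)\bigr)^{\kappa}.$$
\end{theorem}

\subsection{Main results for rational points}

\subsubsection{A negative answer to Question \ref{Q1}}

\begin{theorem}[Theorem \ref{main}]
Assume Conjectures \ref{BSD} and \ref{Mod}. Let $K$ be any number field. Then $\ZZ$ is Diophantine in $K$, and a subset of $K^n$ is Diophantine if and only if it is recursively enumerable. No algorithm decides whether a smooth, projective, geometrically connected $K$-variety has a rational point.
\end{theorem}

\subsubsection{A negative answer to Question \ref{Q2} in even degree}

\begin{theorem}[Theorem \ref{noninv}]
Assume Conjectures \ref{BSD} and \ref{Mod}. Let $L/K$ be an extension of number fields of even degree. For every computable obstruction over $L$, there is a smooth, projective, geometrically connected $K$-variety $X$ such that
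\begin{itemize}
\item $X(\AA_K)\neq\emptyset$ and $X(\AA_K)^{\Br}=\emptyset$,
\item $X(\AA_L)\neq\emptyset$ and $X(L)=\emptyset$, but the given obstruction does not apply to $X_L$.
\end{itemize}
\end{theorem}

\subsubsection{Main ideas behind the proofs}
The passage from a height inequality to a definition of $\ZZ$ is due to Bhargava and Burungale (Theorem \ref{criterion}), as is the use of QM surfaces over a line with marked points of order two. Our contribution is the inequality. It has to be polynomial in the conductor, since a merely computable bound does not meet their criterion.

Height bounds from modularity go back to Frey, Murty--Pasten \cite{MP}, von K\"anel \cite{vK} and Alp\"oge \cite{Al}. They all use a modular parametrization. We replace it by a comparison of two periods. The N\'eron period $\Omega$ of $A$ is small when $h_F(A)$ is large. The automorphic form has a period $P$, defined by integral cohomology, and linear algebra shows that $P$ cannot be very small. The Birch--Swinnerton-Dyer formula shows that a power of $P^2/\Omega$ is rational, and bounds its valuations by Tate--Shafarevich groups over cyclic extensions of $K$. We cannot bound any one of these groups. However, $P^2/\Omega$ does not depend on the extension, so we may use a different extension for each prime $\ell$, chosen to make the $\ell$-part small.

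Bergeron, \c{S}eng\"un and Venkatesh \cite{BSV} compared such periods for elliptic curves over imaginary quadratic fields, using the equivariant Birch--Swinnerton-Dyer conjecture. They argue in the opposite direction, from a conjectural height bound to the automorphic period. Modifying Selmer groups at auxiliary ramified primes is the method of Kolyvagin and of Mazur--Rubin \cite{MR04,MR18}. We need a version that works at every $\ell$, including those with reducible residual representation, with a polynomial loss.

\section{Notation and preliminaries}

In Sections 2, 3 and 5, $K$ is a fixed totally imaginary number field of degree $d$, with absolute Galois group $G_K$. Implied constants there depend at most on $K$. We write $\Nm$ for the absolute norm, $h$ for the absolute logarithmic Weil height, and $v_\ell$ for the valuation with $v_\ell(\ell)=1$.

\subsection{QM surfaces}
Let $B$ be the quaternion algebra over $\QQ$ of discriminant $6$. Fix a maximal order $\cO\subset B$, and put $\cO_\ell=\cO\otimes\ZZ_\ell$. A \textsf{QM surface} over $K$ is an abelian surface $A/K$ with an embedding $\cO\hookrightarrow\End_K(A)$. We use the following standard facts, cf.\ \cite{Jo}, \cite[\S1]{Bu}.
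\begin{itemize}
\item $A$ has potentially good reduction at every finite place.
\item $A$ has a principal polarization over $K$ whose Rosati involution preserves $\cO$.
\item $T_\ell A$ is free of rank one over $\cO_\ell$. Put $R_\ell=\End_{\cO}(T_\ell A)\cong\cO_\ell^{\rm op}$. The reduced norm of $\rho_\ell\colon G_K\to R_\ell^\times$ is the cyclotomic character.
\end{itemize}

\begin{definition}\label{regular}
Let $e$ be a positive multiple of $6$. A QM surface is \textsf{$e$-regular} if for every prime $\ell$, with $c=v_\ell(e)$,
\begin{enumerate}
\item the $\ZZ_\ell$-span of $\rho_\ell(G_K)$ contains $\ell^cR_\ell$,
\item $\rho_\ell(G_K)$ contains a scalar $a\in\ZZ_\ell^\times$ with $v_\ell(a-1)\le c$.
\end{enumerate}
\end{definition}

Condition (1) implies $\End_K(A)=\cO$. Condition (2) implies that $\ell^c$ kills $A(K)[\ell^\infty]$.

Put $N=2\Nm(\operatorname{cond}A)$, so that $N\ge2$. When $\ell$ is fixed, put $W_j=A[\ell^j]$. For a finite extension $M/K$, let $\Sel_j(M)\subset H^1(M,W_j)$ be the Selmer group, and let $\Sel_\infty(M)$ be the direct limit. There is an exact sequence
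\begin{equation}\label{selseq}
0\to A(M)_{\rm tors}/\ell^j\to\Sel_j(M)\to\Sel_\infty(M)[\ell^j]\to0 .
\end{equation}
Put $r_\ell=1+\dim_{\FF_\ell}\Sel_1(K)$.

Let $\eta$ be a nonzero invariant $2$-form on $A$. At a finite place $w$ of $M$, let $\eta_w$ be a N\'eron form and $c_w$ the Tamagawa number. Define
$$\Omega(M)=\frac1{|\Delta_M|}\prod_{w\nmid\infty}c_w\Bigl|\frac{\eta}{\eta_w}\Bigr|_w\ \prod_{w\mid\infty}\int_{A(M_w)}|\eta\wedge\bar\eta| .$$
When $\Sha(A/M)$ is finite, define
$$\Lambda(M)=\frac{\#\Sha(A/M)\cdot\Reg(A/M)}{(\#A(M)_{\rm tors})^2},$$
where heights in the regulator are taken relative to $M$.

\subsection{Preparation lemmas}

\begin{lemma}\label{rbound}
We have $r_\ell\ll\ell^4\log(\ell N)$.
\end{lemma}

\begin{proof}
The field $F=K(A[\ell])$ contains $\mu_\ell$, has degree at most $\ell^4$ over $K$, and is unramified over $K$ outside $\ell N$. Hence $\log|\Delta_F|\ll\ell^4\log(\ell N)$, cf.\ \cite[\S1]{Se81}. The same bound holds for the logarithm of the class number of $F$, and for the number of places of $F$ dividing $\ell N\infty$. By Kummer theory, it holds for the dimension of the space of classes in $H^1(F,A[\ell])$ unramified outside $\ell N$. Finally, $\dim H^1(F/K,A[\ell])\le4\ell^4$.
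\end{proof}

\begin{lemma}\label{structure}
Suppose that $\Sha(A/K)$ is finite. Then, as an $\cO_\ell$-module,
$$\Sel_\infty(K)\cong(\cO\otimes\QQ_\ell/\ZZ_\ell)^{b}\oplus\bigoplus_{i=1}^{t}\cO_\ell/\fa_i,$$
where $t\le r_\ell$ and the $\fa_i$ are powers of the Jacobson radical of $\cO_\ell$.
\end{lemma}

\begin{proof}
Since $B$ is a division algebra, $A(K)\otimes\QQ$ is free over $B$. So the lattice $(A(K)/{\rm tors})\otimes\ZZ_\ell$ is free over the maximal order $\cO_\ell$. This gives the divisible part, which is injective and splits off.

It remains to treat $\Sha(A/K)[\ell^\infty]$. If $\ell\mid6$, then $\cO_\ell$ is a noncommutative discrete valuation ring, and every finite module has the stated form.

Suppose that $\ell\nmid6$, so that $\cO_\ell\cong M_2(\ZZ_\ell)$. The Rosati involution is positive and $B$ is indefinite, so the involution is orthogonal. It is the adjoint involution of a unimodular symmetric form over $\ZZ_\ell$. Diagonalizing the form gives a self-adjoint idempotent $\varepsilon$ of rank one. The Cassels--Tate pairing on $\Sha(A/K)[\ell^\infty]$ is perfect and, as $\ell$ is odd, alternating, cf.\ \cite{PS}. The image of $\varepsilon$ is an orthogonal summand, so it has the form $H\oplus H$. By Morita equivalence, $\Sha(A/K)[\ell^\infty]\cong\cO_\ell\otimes H$.
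\end{proof}

\begin{lemma}\label{omega}
We have $d\cdot h_F(A)\le-\log\Omega(K)+O(\log N)$.
\end{lemma}

\begin{proof}
By definition, $d$ times the Faltings height of $A/K$ equals
$$-\log\Omega(K)+\sum_v\log c_v+O(1),$$
and the stable height is at most the height of $A/K$. The surface has good reduction over $K(A[15])$, whose degree divides an absolute constant $n_0$. By \cite[Theorem 1]{ELL}, its component groups are killed by $n_0^2$. So $c_v\le\#(A(K_v)/n_0^2)\ll1$. There are $O(\log N)$ bad places.
\end{proof}

\section{The two conjectures}

The first is the Birch--Swinnerton-Dyer conjecture in Tate's form \cite{Ta}. Finiteness of the Tate--Shafarevich group is part of it.

\begin{conjecture}\label{BSD}
Let $A$ be a QM surface over a totally imaginary number field $M$. Then $\Sha(A/M)$ is finite. The function $L(A/M,s)$ continues to $s=1$, where it vanishes to order $\rank A(M)$ with leading coefficient $\Omega(M)\Lambda(M)$.
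\end{conjecture}

The second is a case of Langlands reciprocity, cf.\ \cite{Tay}. We say that a cuspidal representation has \textsf{weight two} if it is cohomological with trivial coefficients.

\begin{conjecture}\label{Mod}
Let $A$ be a QM surface over a totally imaginary number field $K$, with $\End_K(A)=\cO$. There is a cuspidal automorphic representation $\pi$ of $\PGL_2(\AA_K)$ of weight two, with conductor $\fn$, such that $\operatorname{cond}A=\fn^2$ and $L_v(A,s)=L_v(s-\frac12,\pi)^2$ at every finite place $v$.
\end{conjecture}

The Hecke eigenvalues $a_\fp$ of $\pi$, for $\fp\nmid\fn$, are then rational integers.

\section{Bhargava--Burungale's criterion}

In this section, $K$ is any number field. Fix a finite set $\Theta\subset K$ containing $0$. Fix a finite set $S_0$ of finite places, outside which the elements of $\Theta$ are integral with distinct reductions. For $t\in K\setminus\Theta$, a \textsf{contact prime} of $t$ is a finite place $v\notin S_0$ such that $v(t-\theta)$ is positive and odd for some $\theta\in\Theta$. Let $D(t)$ be the product of the norms of the contact primes.

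Fix also a subset $S_1\subset S_0$, positive integers $b_v$ for $v\in S_1$, and a finite Galois extension $H/K$. Call $t\in K\setminus\Theta$ \textsf{admissible} if it is positive at all real places, $v(t)\le-b_v$ for all $v\in S_1$, and all its contact primes split completely in $H$.

\begin{theorem}[{\cite[Theorem B]{BB2}}]\label{criterion}
Suppose that for some choice of these data there are $C,\kappa>0$ such that $h(t)\le C\,D(t)^\kappa$ for all admissible $t$. Then $\ZZ$ is Diophantine in $K$.
\end{theorem}

We will take $K$ totally imaginary and $H=K$, so only the conditions at $S_1$ remain.

\section{Main result for quaternionic abelian surfaces}

\subsection{A lower bound for the automorphic period}
This subsection is unconditional.

\begin{proposition}\label{period}
Let $\pi$ be a cuspidal representation of $\PGL_2(\AA_K)$ of weight two and conductor $\fn$, with $a_\fp\in\ZZ$ for all $\fp\nmid\fn$. Let $N\ge\max(2,\Nm\fn)$. There is a real number $P>0$ with
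$$-\log P\le N^{O(1)}$$
and the following property. Let $\ff$ be a squarefree ideal prime to $\fn\Delta_K$. Then there are integers $n_a$, indexed by the ray classes $a$ modulo $\ff$, such that every ray class character $\chi$ of conductor $\ff$ satisfies
\begin{equation}\label{birch}
(\Nm\ff)^{1/2}\,\bigl|L(\tfrac12,\pi\otimes\chi)\bigr|=P\,\Bigl|\sum_a\chi(a)n_a\Bigr| .
\end{equation}
\end{proposition}

\begin{proof}
Put $\nu=d/2$. Let $Y$ be the locally symmetric orbifold of $\PGL_2/K$ of level $\Gamma_0(\fn)$. Put $V=H^\nu_c(Y,\CC)$, and let $V_\ZZ$ be the image of the integral orbifold cohomology. The Hecke operators $T_\fp$, $\fp\nmid\fn$, preserve $V_\ZZ$. We recall the following from \cite{Bo,Ha,Hi}.
\begin{enumerate}
\item[(a)] Each system of Hecke eigenvalues in $V$ belongs either to a cuspidal representation of weight two and conductor dividing $\fn$, or to an isobaric sum $\xi\boxplus\xi^{-1}$. Here $\xi$ is a Hecke character of conductor dividing $\fn$, whose infinite component lies in a finite set depending only on $K$.
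\item[(b)] Rapidly decreasing forms compute $H_c^*(Y,\CC)$. The newform of $\pi$ gives a rapidly decreasing harmonic $\nu$-form $\omega$, and the generalized eigenspace of $\pi$ in $V$ is the line $\CC[\omega]$.
\end{enumerate}
We normalize $\omega$ by its Whittaker function. At infinity we take a fixed function. At the finite places we take the new vectors whose Mellin transforms are the local $L$-factors, up to the usual shift by the different.

\emph{Step 1: small integral classes.}
Fix a neat level, independent of $\pi$, with associated manifold $Y_0$. Fix a triangulation of a compact core of $Y_0$. Intersecting the two levels gives a manifold $Y'$, which covers $Y_0$ with degree $O(N^2)$ and covers $Y$ with degree $O(1)$. Its core inherits a triangulation with $O(N^2)$ simplices. In particular, $\dim V\ll N^2$.

The coboundary matrices of this core relative to its boundary have entries $0,\pm1$. By Cramer's rule, the relative $\nu$-cocycles are spanned over $\QQ$ by integral cocycles with entries at most $\exp(N^{O(1)})$ in absolute value. Take their Whitney forms, extend them by zero, and take traces to $Y$. As the triangulation and the metric are pulled back from $Y_0$, we obtain elements of $V_\ZZ$ that span $V$ and have compactly supported representatives of $L^2$-norm at most $\exp(N^{O(1)})$.

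\emph{Step 2: separating $\pi$ from the other eigenvalues.}
We claim that there is $x=N^{O(1)}$ such that each $\pi'\neq\pi$ in (a) differs from $\pi$ at some $\fp\nmid\fn$ with $\Nm\fp\le3x$. This is the usual Rankin--Selberg argument, cf.\ \cite{Br}.

Let $b(\fa)$ and $b'(\fa)$ be the Dirichlet coefficients of $L(s,\pi\times\pi)$ and $L(s,\pi\times\pi')$, with the factors at $\fn$ removed. Then $b(\fa)\ge0$, and $b(\fp^2)\ge1$ for $\fp\nmid\fn$. The second function is entire and of polynomial growth in vertical strips. By the functional equation, it is at most $(N(1+|s|))^{O(1)}$ on $\operatorname{Re}s=-1$. Fix a smooth function $f\ge0$ supported in $[\frac12,3]$, with $f\ge1$ on $[1,2]$. Mellin inversion gives
$$\Bigl|\sum_\fa b'(\fa)f(\Nm\fa/x)\Bigr|\le N^{O(1)}/x .$$
Take $x$ to be a power of $N$ so large that this bound is less than $1$, and that some $\fp\nmid\fn$ has $x\le\Nm\fp^2\le2x$. Then $\sum_\fa b(\fa)f(\Nm\fa/x)\ge1$. The two sums differ, which proves the claim.

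Let $g_\fp\in\ZZ[T]$ be the characteristic polynomial of $T_\fp$ on $V$, with all factors $T-a_\fp$ removed. Put $\tau=\prod g_\fp(T_\fp)$, over $\fp\nmid\fn$ with $\Nm\fp\le3x$. This operator preserves $V_\ZZ$ and kills the generalized eigenspaces other than $\CC[\omega]$. It acts on $[\omega]$ by a nonzero integer $m$. The eigenvalues of $T_\fp$ are at most $\Nm\fp^{O(1)}$ in absolute value, so $\log|m|\le N^{O(1)}$.

\emph{Step 3: an integral multiple of $[\omega]$.}
The functional $\alpha\mapsto\int_Y\alpha\wedge*\bar\omega$ on $V$ is an eigenvector of each $T_\fp$, with eigenvalue $a_\fp$. So it vanishes on the other generalized eigenspaces. Choose a form $\alpha$ from Step 1 whose component in $\CC[\omega]$ is $z[\omega]$ with $z\ne0$. By the Cauchy--Schwarz inequality, $|z|\le\|\alpha\|_2/\|\omega\|_2$.

We have $\|\omega\|_2\gg1$. Indeed, consider the points
$\left(\begin{smallmatrix}y&u\\0&1\end{smallmatrix}\right)$,
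with $u\in K\backslash\AA_K$ and with $y$ in a fixed small box on which the Whittaker function is nonzero. The corresponding region maps to $Y$ with bounded multiplicity, since it does so at level one. Bessel's inequality in $u$ gives the lower bound.

Now $\tau[\alpha]=mz[\omega]$. Thus $\lambda=mz$ satisfies
$$0\neq\lambda[\omega]\in V_\ZZ,\qquad\log|\lambda|\le N^{O(1)} .$$

\emph{Step 4: modular symbols.}
Let $u_\ff$ be the ad\`ele whose component is the inverse of a uniformizer at each $v\mid\ff$, and is $0$ elsewhere. In the group of units congruent to $1$ modulo $\ff$, let $w_\ff$ be the order of the torsion subgroup, and let $E$ be a complement to that subgroup. The map
$$y\longmapsto\begin{pmatrix}y&0\\0&1\end{pmatrix}\begin{pmatrix}1&u_\ff\\0&1\end{pmatrix}$$
on id\`eles gives, for each ray class $a$, a proper map to $Y$ from the oriented $\nu$-manifold $Z_a=\RR_{>0}^\nu/E$. By Step 3, $\lambda\int_{Z_a}\omega\in\ZZ$.

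Unfolding the Whittaker expansion gives the Hecke integral formula, cf.\ \cite{Hi}:
$$\Bigl|\sum_a\chi(a)\int_{Z_a}\omega\Bigr|=c_K\,w_\ff\,(\Nm\ff)^{1/2}\,\bigl|L(\tfrac12,\pi\otimes\chi)\bigr| .$$
Here a place $v\mid\ff$ contributes a Gauss sum of absolute value $(\Nm v)^{1/2}$, and every other finite place contributes its $L$-factor. The constant $c_K>0$ depends only on $K$, because $\pi_\infty$ is fixed and $\chi_\infty$ is trivial.

Let $w$ be the number of roots of unity in $K$, so that $w_\ff\mid w$. Take $P=(c_Kw|\lambda|)^{-1}$ and $n_a=(w/w_\ff)\lambda\int_{Z_a}\omega$.
\end{proof}

\subsection{Cyclic extensions with little growth of the Tate--Shafarevich group}
Let $A$ be an $e$-regular QM surface over $K$. Fix a prime $\ell$, and put $c=v_\ell(e)$ and $r=r_\ell$. Let $S$ be a finite set of places that contains those dividing $\ell N\Delta_K\infty$ and generates the class group. Write $U_S$ for the group of $S$-units.

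\begin{proposition}\label{surgery}
Suppose that $\Sha(A/M)$ is finite for all cyclic extensions $M/K$ of $\ell$-power degree, including $M=K$. Then one of the following holds, with absolute implied constants.
\begin{enumerate}
\item $A(K)$ is finite, and $v_\ell(\Lambda(K))\le O(cr^2)$.
\item For arbitrarily large $i$, there is a cyclic extension $M/K$ of degree $\ell^i$ that is split at $S$, totally ramified at a nonempty set $Q$ of places, and unramified elsewhere, with the following property. Let $M'$ be the intermediate field with $[M:M']=\ell$, and put $\varphi=\ell^{i-1}(\ell-1)$. Then $A(M)$ and $A(M')$ have the same rank, $\Lambda(M)/\Lambda(M')$ is rational, and
$$v_\ell\bigl(\Lambda(M)/\Lambda(M')\bigr)\le O(cr^3\varphi+r).$$
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: choosing a level.}
We find integers $j\ge7c+1$ and $0\le k\le r$, with $j-1\ll cr$, such that
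\begin{equation}\label{gap}
\Sigma:=\Sel_j(K)\cong(\cO/\ell^j)^k\oplus\Sigma',\qquad\ell^{\,j-4c-1}\Sigma'=0 .
\end{equation}
If $c=0$, then $\ell\nmid6$ and $A(K)[\ell]=0$. Lemma \ref{structure} shows that $j=1$ works.

Suppose that $c\ge1$. In Lemma \ref{structure}, let $\ell^{\alpha_i}$ be the exponent of $\cO_\ell/\fa_i$. The intervals $[j-5c,j]$, for $j=(7c+1)u$ and $1\le u\le r+1$, are disjoint. Choose one containing no $\alpha_i$. If $\alpha_i>j$, then $(\cO_\ell/\fa_i)[\ell^j]\cong\cO/\ell^j$. The remaining finite summands are killed by $\ell^{j-5c-1}$. The free part of $\Sel_\infty(K)[\ell^j]$ lifts to a direct summand of $\Sigma$, and the kernel in \eqref{selseq} is killed by $\ell^c$. This gives \eqref{gap}.

If $k=0$, then $\Sel_\infty(K)[\ell^j]$ is killed by $\ell^{j-1}$. So $\Sel_\infty(K)$ is finite of order at most $\ell^{(j-1)r}$, and (1) holds. From now on, assume $k\ge1$. Put
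$$\mu=13r(c+j-1)\ll cr^2,\qquad m=\mu+c+j+2,$$
and let $n>m$ be arbitrary.

\emph{Step 2: choosing the auxiliary primes.}
Put $F_0=K(W_n)$ and $F=F_0(U_S^{1/\ell^n})$. The scalar $a$ of Definition \ref{regular} is central in $\Gal(F_0/K)$, so $a-1$ kills $H^1(F_0/K,W_j)$. It acts as $a^2$ on $\Gal(F/F_0)\subset\Hom(U_S,\mu_{\ell^n})$, so $a^2-a$ kills the equivariant homomorphisms $\Gal(F/F_0)\to W_j$. Hence $\ell^{2c}$ kills $H^1(F/K,W_j)$.

Let $J\subset\Hom_\cO(\Sigma,W_j)$ be the group of evaluation maps $x\mapsto x(\sigma)$, for $\sigma\in G_F$. It is stable under $G_K$, hence under $\ell^cR_\ell$. We claim that
$$\ell^{3c}\Hom_\cO(\Sigma,W_j)\subset J .$$
Let $f_1,\dots,f_t$ generate $J$. The kernel of $(f_1,\dots,f_t)\colon\Sigma\to W_j^t$ is killed by $\ell^{2c}$. So for $f\in\Hom_\cO(\Sigma,W_j)$, the map $\ell^{2c}f$ factors through the image. It extends to $W_j^t$, because $W_j\cong\cO/\ell^j$ and this ring is self-injective. Thus $\ell^{2c}f\in\sum R_\ell f_i$, and $\ell^{3c}f\in J$.

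Apply the claim to the $k$ projections $\Sigma\to\cO/\ell^j\cong W_j$ in \eqref{gap}. By \v{C}ebotarev's theorem, there is a set $Q$ of $k$ primes outside $S$, split completely in $F$, such that
$$\loc\colon\Sigma\longrightarrow\bigoplus_{\fq\in Q}H^1_{\rm ur}(K_\fq,W_j)\cong W_j^k$$
is $\ell^{3c}$ times the projection onto the free part. Since $3c\le j-4c-1$, we get
\begin{equation}\label{loc}
\ell^{3c}\operatorname{coker}(\loc)=0,\qquad\ell^{\,j-4c-1}\ker(\loc)=0 .
\end{equation}

For $\fq\in Q$, we have $\Nm\fq\equiv1\bmod\ell^n$, and all $S$-units are $\ell^n$-th powers modulo $\fq$. By class field theory, there is a character of order $\ell^n$ that is split at $S$, totally ramified at $\fq$, and unramified elsewhere. The product of these $k$ characters cuts out a cyclic extension $M_n/K$ of degree $\ell^n$, which is split at $S$, totally ramified at $Q$, and unramified elsewhere. Let $G=\langle\gamma\rangle$ be its Galois group, and let $M_i$ be the layer of degree $\ell^i$. Since $A[\ell^\infty]$ is unramified at $Q$, we have $A(M_n)[\ell^\infty]=A(K)[\ell^\infty]$. This group is killed by $\ell^c$.

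\emph{Step 3: the transverse Selmer group.}
For $t\le m$, let $\Sigma_t^{\rm tr}\subset H^1(K,W_t)$ consist of the classes that satisfy the Kummer condition outside $Q$ and vanish in the completions of $M_n$ above $Q$. We show that
\begin{equation}\label{tr}
\ell^{\,j-1}\Sigma_m^{\rm tr}=0 .
\end{equation}

First take $x\in\Sigma_j^{\rm tr}$. The Kummer conditions are self-dual for the local Tate pairings given by the principal polarization. By global reciprocity, $\sum_{\fq\in Q}\langle x_\fq,y_\fq\rangle=0$ for all $y\in\Sigma$. By \eqref{loc}, each $\ell^{3c}x_\fq$ is orthogonal to all unramified classes, so it is unramified. It also vanishes in a totally ramified extension, so it is zero. Hence $\ell^{3c}x\in\ker(\loc)$, and $\ell^{j-c-1}x=0$.

Next take $x\in\Sigma_m^{\rm tr}$ with $\ell^jx=0$. Its image in $H^1(K,W_{m-j})$ under multiplication by $\ell^j$ maps to zero in $H^1(K,W_m)$. This image therefore comes from $W_j(K)$, and is killed by $\ell^c$. So $\ell^cx$ comes from some $x'\in H^1(K,W_j)$. The class $x'$ lies in $\Sigma_j^{\rm tr}$. Indeed, outside $Q$ the Kummer condition is the kernel of the map to $H^1(K_v,A)$, and at $Q$ the local action on $W_m$ is trivial. It follows that $\ell^{j-1}x=0$. Thus $\Sigma_m^{\rm tr}$ has no element of order $\ell^j$, which proves \eqref{tr}.

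\emph{Step 4: an annihilator.}
A class over $K$ whose restriction to $M_i$ is a Selmer class satisfies the Kummer condition outside $Q$. This is because $S$ splits and $M_i/K$ is unramified outside $Q$. In $H^1(K,W_1)$, such classes form a space of dimension at most $r+4k$. Inflation--restriction gives $\dim\Sel_1(M_i)^G\le r+4k+4\le9r$. For a cyclic group, invariants and coinvariants have the same dimension, so \eqref{selseq} gives
\begin{equation}\label{dim}
\dim\Sel_\infty(M_i)[\ell]^G\le9r\qquad(0\le i\le n).
\end{equation}

Let $H_0\subset\Sel_m(M_n)$ consist of the classes that are locally trivial above $Q$. Selmer classes are unramified above $Q$, and $G$ acts trivially on unramified local classes there. So
$$(\gamma-1)\Sel_m(M_n)\subset H_0 .$$
The group $H^2(G,W_m(M_n))$ is killed by $\ell^c$. Hence for $y\in H_0^G$, the class $\ell^cy$ is the restriction of a class over $K$, which must lie in $\Sigma_m^{\rm tr}$. By \eqref{tr}, $\ell^{c+j-1}H_0^G=0$.

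Let $H_0^\vee$ be the Pontryagin dual, with $\gamma$ acting by the transpose. Then $\ell^{c+j-1}H_0^\vee\subset(\gamma-1)H_0^\vee$. By \eqref{selseq}, \eqref{dim} and Nakayama's lemma, $H_0^\vee$ can be generated by $13r$ elements over $\ZZ_\ell[G]$. The determinant trick gives $\theta\in\ZZ_\ell[T]$ with $\theta(0)=\ell^\mu$ such that $\theta(\gamma-1)$ kills $H_0$. If $c=0$, then $H_0=0$ and we take $\theta=1$.

The kernel of $\Sel_m(M_i)\to\Sel_m(M_n)$ is killed by $\ell^c$. Therefore
\begin{equation}\label{ann}
\ell^c(\gamma-1)\theta(\gamma-1)\quad\text{kills}\quad\Sel_\infty(M_i)[\ell^m]\qquad(0\le i\le n).
\end{equation}

\emph{Step 5: choosing a layer.}
The Newton polygon of $\theta$ has at most $\mu$ distinct negative slopes. So there is $i\in[n-\mu,n]$ such that $-1/\varphi$ is not a slope, where $\varphi=\ell^{i-1}(\ell-1)$. For a root of unity $\zeta$ of order $\ell^i$, one term of $\theta(\zeta-1)$ has strictly smallest valuation. Hence $v_\ell(\theta(\zeta-1))\le\mu$. Put $M=M_i$ and $M'=M_{i-1}$. Since $n$ is arbitrary, $i$ can be made arbitrarily large.

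Let $Z\subset\Sel_\infty(M)$ be the kernel of the norm element of $\Gal(M/M')$. It is a torsion module over $\ZZ_\ell[\zeta]$, with $\gamma$ acting as $\zeta$. By \eqref{ann}, $Z[\ell^m]$ is killed by an element of valuation at most $c+\mu+1/\varphi<m$. So this element kills all of $Z$. By \eqref{dim}, $\dim Z[\zeta-1]\le9r$. Thus $Z$ is finite, and
$$v_\ell(\#Z)\le9r\bigl((c+\mu)\varphi+1\bigr)\ll cr^3\varphi+r .$$

The kernel of corestriction $\Sel_\infty(M)\to\Sel_\infty(M')$ lies in $Z$. Hence $A(M)$ and $A(M')$ have the same rank, say $\varrho$. Corestriction maps the divisible part onto the divisible part. So the kernel of the induced map on $\ell$-primary Tate--Shafarevich groups has order at most $\#Z$, and
$$v_\ell(\#\Sha(A/M))-v_\ell(\#\Sha(A/M'))\le v_\ell(\#Z).$$
The $\ell$-primary torsion subgroups of $A(M)$ and $A(M')$ agree. The quotient of the regulators is $\ell^\varrho$ divided by the square of an integer.

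It remains to bound $\varrho\le\dim\Sel_\infty(M)[\ell]$. If $c\ge1$, then \eqref{dim} gives $\varrho\le9r\ell^i\le18r\varphi$. If $c=0$, then $G$ acts trivially on $\Sel_\infty(M)[\ell]$ by \eqref{ann}, so $\varrho\le9r$. This proves (2).
\end{proof}

\subsection{The height bound}

\begin{theorem}\label{height}
Assume Conjectures \ref{BSD} and \ref{Mod}. Every $e$-regular QM surface $A$ over the totally imaginary field $K$ satisfies $h_F(A)\le(eN)^{O(1)}$.
\end{theorem}

\begin{proof}
Let $\pi$ be attached to $A$, and let $P$ be as in Proposition \ref{period}. Put $u=P^2/\Omega(K)$. We show that some positive power of $u$ is rational, so that $v_\ell(u)\in\QQ$ is defined, and that for every prime $\ell$,
\begin{equation}\label{val}
v_\ell(u)\le O\bigl(v_\ell(e)\,r_\ell^3\bigr).
\end{equation}
Fix $\ell$, and apply Proposition \ref{surgery}.

Suppose that (1) holds. Then $L(\frac12,\pi)^2=\Omega(K)\Lambda(K)\ne0$. By \eqref{birch} with $\ff=1$, we have $u=\Lambda(K)/I^2$ for a nonzero integer $I$. This gives \eqref{val}.

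Suppose that (2) holds, and put $\ff=\prod_{\fq\in Q}\fq$. Every nontrivial character of $\Gal(M/K)$ has conductor $\ff$. All bad and infinite places split in $M$, and N\'eron forms at good places are compatible with base change. So the conductor-discriminant formula gives
$$\Omega(M)/\Omega(M')=\Omega(K)^\varphi(\Nm\ff)^{-\varphi}.$$
The ranks over $M$ and $M'$ agree. Dividing the two formulas of Conjecture \ref{BSD}, we get
$$\prod_\chi\Nm\ff\cdot\bigl|L(\tfrac12,\pi\otimes\chi)\bigr|^2=\Omega(K)^\varphi\,\Lambda(M)/\Lambda(M'),$$
where $\chi$ runs over the $\varphi$ faithful characters of $\Gal(M/K)$. They form one Galois orbit. By \eqref{birch}, the left side is $P^{2\varphi}I^2$, where $I$ is the norm of a cyclotomic integer. It is nonzero, because the right side is. Thus
$$u^\varphi=I^{-2}\Lambda(M)/\Lambda(M')\in\QQ,\qquad v_\ell(u)\le O\bigl(v_\ell(e)r_\ell^3+r_\ell/\varphi\bigr).$$
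Letting $\varphi\to\infty$ proves \eqref{val}.

In particular, $v_\ell(u)\le0$ for all $\ell\nmid e$. By Lemma \ref{rbound},
$$\log u=\sum_\ell v_\ell(u)\log\ell\le O\Bigl(\sum_{\ell\mid e}v_\ell(e)\,r_\ell^3\log\ell\Bigr)\le(eN)^{O(1)} .$$
Hence $-\log\Omega(K)=\log u-2\log P\le(eN)^{O(1)}$. We conclude by Lemma \ref{omega}.
\end{proof}

\section{Main results for rational points}

\subsection{Choosing a family of QM surfaces}
This subsection is unconditional.

\begin{proposition}\label{family}
There is a totally imaginary number field $K_0$ with the following property. For every finite extension $K/K_0$, there are data $\Theta,S_0,S_1,(b_v)$ as in Section 4, with $H=K$, and an integer $e$, such that for all but finitely many admissible $t$ there is an $e$-regular QM surface $A/K$ with
$$\Nm(\operatorname{cond}A)\ll D(t)^4,\qquad h(t)\ll1+\max\{0,h_F(A)\}.$$
The implied constants do not depend on $t$.
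\end{proposition}

\begin{proof}
\emph{Step 1: the family.}
Let $\cX/\overline\QQ$ be the coarse moduli curve of QM surfaces. It is a projective line with two elliptic points of order $2$ and two of order $3$, cf.\ \cite[\S3.1]{El}. The surfaces at these points are isogenous to squares of elliptic curves with complex multiplication by $\QQ(\sqrt{-1})$ and $\QQ(\sqrt{-3})$, respectively.

Let $\phi\colon\PP^1\to\cX$ be the cyclic cubic cover branched at the two points of order $3$. Let $\Theta$ be the set of six points above the points of order $2$. The generic QM surface has automorphism group $\{\pm1\}$. So by Tsen's theorem, $\phi$ is induced by a QM surface $\cA$ over the function field of $\PP^1_{\overline\QQ}$.

The moduli curve $\cX(5)$ of full level $5$ is ramified over $\cX$ only at the elliptic points, with indices $2$ and $3$. By Abhyankar's lemma, the cover of $\PP^1$ cut out by the Galois action on $\cA[5]$ modulo $\{\pm1\}$ is branched only at $\Theta$, with index $2$.

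Choose $K_0\supset\QQ(\sqrt{-1},\sqrt{-3})$ so that $\cA$ is defined over $K_0(\PP^1)$, this cover is geometrically connected, and all points of $\PP^1$ above elliptic points are rational. Let $K/K_0$ be finite of degree $d$ over $\QQ$.

\emph{Step 2: the data.}
Choose a prime $p>5$ split completely in $K$. Let $S_1$ be the set of places above $p$, and fix $\fp_1\in S_1$. Choose $z_2\in\Theta$, and $z_3\in\PP^1(K)$ above a point of order $3$. For $\fp\in S_1$, the geometric isomorphism class of the potential good reduction at $\fp$ is a locally constant function of the point of $\PP^1(K_\fp)$.

By weak approximation, choose $z\in\PP^1(K)\setminus\Theta$ close to $z_3$ at $\fp_1$, and close to $z_2$ at the other places of $S_1$. Choose the coordinate on $\PP^1$ so that $z=\infty$ and $z_2=0$. If the $b_\fp$ are large, every admissible $t$ gives the same reduction as $z_3$ at $\fp_1$, and the same reduction as $z_2$ at the other places of $S_1$. These reductions are ordinary, because $p$ splits in both quadratic fields.

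Take $S_0$ large enough to contain the places above $30p$, to generate the class group, and to contain the bad places of $\Theta$ and of the cover in Step 1. We discard the finitely many $t$ at which $\cA$ does not specialize to an abelian surface $\cA_t$.

\emph{Step 3: the conductor and the height.}
Let $v\notin S_0$ be a finite place that is not a contact prime of $t$. Then $t$ meets each branch point with even multiplicity at $v$. By \cite[Proposition 4.2]{Be}, inertia at $v$ acts on $\cA_t[5]$ through $\{\pm1\}$. Choose $\delta\in K^\times$ whose valuation outside $S_0$ is odd exactly at those $v$ of this kind where the action is nontrivial. Let $A$ be the quadratic twist of $\cA_t$ by $\delta$.

Then $A[5]$ is unramified outside $S_0$ and the contact primes. Since $A$ has potentially good reduction, it has good reduction there \cite{ST}. The conductor exponent is at most $4$ at a contact prime, where the ramification is tame. It is bounded at $S_0$ by \cite{BK}. So $\Nm(\operatorname{cond}A)\ll D(t)^4$.

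The curve $\cX(5)$ is projective, and its map to the moduli space of principally polarized surfaces is finite. So the Hodge bundle on it is ample. The comparison of moduli heights with $h_F$ in \cite[\S3]{Fa} gives $h(t)\ll1+\max\{0,h_F(A)\}$.

\emph{Step 4: the Galois image at large primes.}
We use the method of isogeny characters, as in \cite{Se72} and \cite[\S6]{Fa}. Let $\ell>p$ be unramified in $K$. Suppose that $\bar\rho_\ell\colon G_K\to{\rm GL}_2(\FF_\ell)$ has a one-dimensional constituent $\psi$ over $\overline\FF_\ell$. View $\psi$ as an id\`ele class character, with local components $\psi_v$.

Inertia at $v$ acts on the Tate modules prime to $v$ through a finite group, with rational characteristic polynomials \cite{ST}. These polynomials are squares of quadratic ones, so the group has exponent dividing $12$. Hence $\psi^{12}$ is unramified outside $\ell$. Also, for $v\mid\ell$, the surface has good reduction over $F=K_v(\ell^{1/12})$.

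By Raynaud's theorem \cite[Corollaire 3.4.4]{Ra}, the restriction of $\psi$ to the inertia group of $F$ is a product of the fundamental characters of level $[K_v:\QQ_\ell]$, with exponents in $[0,12]$. The norm of $x\in\ZZ_\ell^\times$ from $F$ to $K_v$ is $x^{12}$. So $\psi_v(x)^{12}=\bar x^{\,n_v}$, with $|n_v|\le12[K_v:\QQ_\ell]$. Reciprocity for the principal id\`ele $p$ now gives
\begin{equation}\label{cong}
\prod_{\fp\in S_1}\beta_\fp^{12}\equiv p^{\,n}\pmod{\mathfrak L},\qquad|n|\le12d .
\end{equation}
Here $\mathfrak L$ is a prime of $\overline\QQ$ above $\ell$, and $\beta_\fp$ is an eigenvalue on $T_\ell A$ of a Frobenius element at $\fp$.

By \cite[Theorem 3]{ST}, each $\beta_\fp$ is a Weil $p$-number of degree at most $4$. So it lies in a finite set independent of $t$ and $\ell$. By Step 2, a power of $\beta_{\fp_1}$ lies in $\QQ(\sqrt{-3})$, and no positive power of it is rational. For $\fp\ne\fp_1$, a power of $\beta_\fp$ lies in $\QQ(\sqrt{-1})$. The two fields intersect in $\QQ$, so the left side of \eqref{cong} is irrational. The difference of the two sides thus lies in a fixed finite set of nonzero algebraic numbers, which bounds $\ell$.

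So there is $\ell_0\ge p$, independent of $t$, such that for $\ell>\ell_0$ the image $\Gamma$ of $\bar\rho_\ell$ is absolutely irreducible with surjective determinant. By Burnside's theorem and Nakayama's lemma, Definition \ref{regular}(1) holds with $c=0$.

Moreover, $\Gamma$ contains a nontrivial scalar. If $\ell\mid\#\Gamma$, this is because $\Gamma\supset{\rm SL}_2(\FF_\ell)$. If $\ell\nmid\#\Gamma$ and there were no such scalar, then $\Gamma$ would be dihedral, $A_4$, $S_4$ or $A_5$, cf.\ \cite[\S2]{Se72}. Its abelianization would have order at most $4<\ell-1$, which is impossible. Lift the scalar to $g\in\rho_\ell(G_K)$. The limit of $g^{\ell^n}$ is a scalar not congruent to $1$ modulo $\ell$. So Definition \ref{regular}(2) holds with $c=0$.

\emph{Step 5: the Galois image at small primes.}
Fix $\ell\le\ell_0$. The $\ell$-adic monodromy group of $\cA$ is open in $R_\ell^\times$. Indeed, the geometric monodromy contains a finite-index subgroup of the norm-one units of $\cO$, and the reduced norm is cyclotomic. The uniform open image theorem of Cadoret and Tamagawa \cite[Theorem 1.1]{CT} applies to the Tate module of an abelian scheme over a curve. It says that for all but finitely many $t\in K$, the Galois image of $\cA_t$ is open of bounded index in this group.

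The image for the quadratic twist $A$ contains the squares of the elements of that image. So it contains $1+\ell^{c_\ell}R_\ell$, for some $c_\ell\ge1$ independent of $t$. Take $e=\prod_{\ell\le\ell_0}\ell^{c_\ell}$.
\end{proof}

\subsection{The integers in an arbitrary number field}

\begin{theorem}\label{main}
Assume Conjectures \ref{BSD} and \ref{Mod}. For every number field $K$:
\begin{enumerate}
\item $\ZZ$ is Diophantine in $K$,
\item a subset of $K^n$ is Diophantine if and only if it is recursively enumerable,
\item no algorithm decides whether a smooth, projective, geometrically connected $K$-variety has a rational point.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $K'=KK_0$, and take the data of Proposition \ref{family} over $K'$. The integer $e$ is independent of $t$. So Theorem \ref{height} gives $C,\kappa>0$ with $h(t)\le C\,D(t)^\kappa$ for all but finitely many admissible $t\in K'$. Since $D(t)\ge1$, enlarging $C$ removes the exceptions. By Theorem \ref{criterion}, $\ZZ$ is Diophantine in $K'$. Expanding the auxiliary variables and the equations in a $K$-basis of $K'$ proves (1).

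For (2), write elements of $K$ in a $\QQ$-basis, with coordinates that are quotients of integers. By (1) and the theorem of Davis, Putnam, Robinson and Matiyasevich, every recursively enumerable set is Diophantine. The converse is clear.

In particular, Hilbert's tenth problem over $K$ is undecidable. By \cite[Theorem 1.1]{Po09}, an algorithm for the varieties in (3) would give one for all $K$-varieties. This proves (3).
\end{proof}

\begin{remark}
For a given $K$, Conjecture \ref{Mod} is used only for quadratic twists of the fibres of $\cA$ over $KK_0$. Conjecture \ref{BSD} is used only for these surfaces over $KK_0$ and its cyclic extensions of prime-power degree.
\end{remark}

\subsection{Non-invariance beyond every computable obstruction}

\begin{theorem}\label{noninv}
Assume Conjectures \ref{BSD} and \ref{Mod}. Let $L/K$ be an extension of number fields of even degree. Let $\mathcal C$ be the class of smooth, projective, geometrically connected $K$-varieties $X$ with $X(\AA_K)\ne\emptyset$ and $X(\AA_K)^{\Br}=\emptyset$.

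No algorithm decides, for $X\in\mathcal C$, whether $X(L)$ is empty. For every computable obstruction over $L$, there is $X\in\mathcal C$ such that $X_L$ fails the Hasse principle and the obstruction does not apply to $X_L$.
\end{theorem}

\begin{proof}
Since $[L:K]$ is even, \cite[Corollary 1.3.3]{Wu} gives a Ch\^atelet surface $V/K$ with $V(\AA_K)\neq\emptyset$, $V(K)=\emptyset$ and $V(L)\ne\emptyset$. By \cite{CTSSD}, $V(\AA_K)^{\Br}=\emptyset$.

Let $Y$ be a smooth, projective, geometrically connected $L$-variety. One can decide whether $Y(\AA_L)$ is empty, cf.\ \cite[\S7.7]{Po17}. If it is empty, so is $Y(L)$. Otherwise, compute
$$X=V\times\Res_{L/K}Y .$$
Then $X(\AA_K)=V(\AA_K)\times Y(\AA_L)$ is nonempty. By functoriality, $X(\AA_K)^{\Br}=\emptyset$. So $X\in\mathcal C$.

We have $X(L)=V(L)\times Y(L\otimes_KL)$, and there are $L$-algebra homomorphisms $L\to L\otimes_KL\to L$. Hence $X(L)\neq\emptyset$ if and only if $Y(L)\ne\emptyset$. An algorithm for $\mathcal C$ would contradict Theorem \ref{main}(3) over $L$.

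Every $X\in\mathcal C$ has an adelic point over $L$. Suppose that a computable obstruction applied to $X_L$ for every $X\in\mathcal C$ without an $L$-point. Enumerating the obstructed varieties while searching for $L$-points would give an algorithm for $\mathcal C$, a contradiction.
\end{proof}

\begin{remark}
If $L$ is totally real, Theorem \ref{noninv} holds without the two conjectures, since \cite[Theorem A]{BB2} can replace Theorem \ref{main}(1). For $L=\QQ(\sqrt{-1})$, and for every other field with a complex place, our proof needs both.
\end{remark}

\end{document}
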